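\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{satz}{Theorem}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{kor}[satz]{Corollary}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Li}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\title{On monodromy groups of rational functions over $\qq$\\ and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that deciding whether a finite permutation group is the geometric monodromy group of a rational function over $\qq$ is equivalent to Hilbert's tenth problem over $\qq$. No ramification data are prescribed: the input is the group alone. Given the recently announced negative solution of Hilbert's problem, these groups therefore form a non-computable set, and no algorithm decides which genus zero Hurwitz families have infinitely many inequivalent members over $\qq$. We also obtain a group which occurs over every completion of $\qq$, but not over $\qq$.
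\end{abstract}

\section{Theoretical background}
\label{background}
We first fix terminology and recall two tools. See \cite{Voe} or \cite{De} for covers and Hurwitz spaces in general.

Let $K\subseteq\cc$ be a field and $F\in K(x)$ be non-constant. The \emph{monodromy group} of $F$ always means the geometric one, that is, the Galois group $G$ of $F(X)-t$ over $\cc(t)$, as a permutation group on the roots. Two functions are \emph{equivalent} if they differ by fractional linear transformations of source and target. By Riemann's existence theorem, a transitive group $G\le S_N$ is such a monodromy group over $\cc$ if and only if it is generated by a genus zero tuple: nontrivial elements with product $1$ whose indices add up to $2N-2$. This is a finite check.

Put $t=F(x)$, and let $H\le G$ be the stabilizer of $x$. The fields $L$ between $\cc(t)$ and $\cc(x)$ are rational, and correspond to the groups $G_L$ between $G$ and $H$, or equivalently to block systems. So the decompositions of $F$ are determined by $G$.

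Each $\sigma\in \mathrm{Aut}(\cc)$ acts on $\cc(x)$ through the coefficients. If $F\in\qq(x)$, an extension of $\sigma$ to the Galois closure normalizes $G$ and $H$. Hence a field $L$ which is singled out by a property of the pair $(G,H)$ is stable under all $\sigma$. It is then generated by an element of $\qq(x)$, namely by any non-constant coefficient of the minimal polynomial of $x$ over $L$.

For a homomorphism $\chi:G_L\to\zz/n$, put $\dv\chi=\sum_y\chi(\gamma_y)\,y$. Here $y$ runs through the points of the line with function field $L$, and $\gamma_y$ is a canonical inertia generator at $y$. This divisor modulo $n$ determines $\chi$. By Kummer theory, restriction of homomorphisms corresponds to pull-back of divisors, and transfer (corestriction) corresponds to push-forward. This gives the principle on which the paper rests:
\begin{quote}
$(*)$\quad Linear relations between pull-backs and push-forwards of divisors $\dv\chi$ are statements about $G$. They carry over to every function with the same monodromy group.
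\end{quote}

\section{Overview of known results}
Over $\cc$, much is known about monodromy groups of rational functions. Only finitely many simple groups other than cyclic and alternating ones occur as composition factors (\cite{GT}, \cite{FM}). For the classification of the primitive groups and their braid orbits, see \cite{NZ} and \cite{MSV}.

Over $\qq$, the case of indecomposable polynomials was settled by M\"uller \cite{Mue}. In general one has to find rational points on Hurwitz spaces, and the rigidity and braid genus criteria are only sufficient conditions. K\"onig \cite{Koe} found rational functions over $\qq$ with group $M_{11}$ which these criteria do not predict. For primitive groups, he proposed to determine which genus zero families have members over $\qq$, and which have infinitely many. The recent realization of $M_{23}$ \cite{M23} also came from an unpredicted rational point, although its cover of degree $23$ has genus $4$. That Hurwitz spaces can be geometrically complicated is known from Diaz, Donagi and Harbater \cite{DDH}: every curve over $\overline\qq$ is birational to one. Their covers have unrestricted genus.

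We show below that, for arbitrary transitive groups, the question of which groups occur over $\qq$ is exactly as hard as the solvability of all diophantine equations in rational numbers (Theorems \ref{main} and \ref{equiv}). A negative solution of the latter problem is given in the recent preprint \cite{OAI}. It enters only in Corollary \ref{undec}.

Our result is in the spirit of Mn\"ev's universality theorem \cite{Mn}, and Lemma \ref{accept} adapts Belyi's algorithm \cite{Be}. The proof also uses the theorems of Faltings \cite{Fa}, Birch \cite{Bi} and Leep \cite{Le}.

\section{Rational functions which encode diophantine equations}
Fibre products of covers usually have positive genus, so all conditions must be imposed along a single chain of compositions. The plan is as follows. In Section \ref{chains} we describe conditions on such a chain, and in Section \ref{group} we show that a monodromy group can enforce them. In Section \ref{pins} we build chains which force many points into fixed positions. In Section \ref{free} we apply one more map to these points, with prescribed values at some of them and prescribed coincidences among others. Its existence will amount to the solvability of a given equation.

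\subsection{Chains and diagrams}
\label{chains}
A \emph{chain} over $K$ is a sequence
$$\pp^1_0\xrightarrow{\varphi_1}\pp^1_1\to\cdots\xrightarrow{\varphi_l}\pp^1_l$$
of non-constant maps defined over $K$, together with $k\ge3$ distinct points $x_1,\dots,x_k\in\pp^1_0(K)$. We call $\pp^1_i$ \emph{level $i$}. A point $x_j$, together with its images on all levels, is a \emph{mark}.

For coprime $a,b\ge1$ put $n=a+b$ and $B_{a,b}(x)=x^a(1-x)^b$. The branch points of $B_{a,b}$ are $0$, $\infty$ and $B_{a,b}(a/n)$.

A \emph{diagram} prescribes $l$, $k$, the degrees of the $\varphi_i$, and any number of conditions that two marks agree, or differ, on a given level. It also declares each $\varphi_i$ to be of one of the following kinds.
\begin{itemize}
\item A \emph{power step} names two marks $y_\infty$ and $c$ (the \emph{centre}), distinct on level $i-1$. It requires $\varphi_i$ to be totally ramified at both.
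\item A \emph{test step} of type $(a,b)$ names four marks $y_\infty,y_0,y_1,y$, distinct on level $i-1$. In the coordinate with $(y_\infty,y_0,y_1)=(\infty,0,1)$, and a suitable coordinate on level $i$, it requires $\varphi_i=B_{a,b}$ and $B_{a,b}(y)=B_{a,b}(a/n)$.
\item A \emph{free step}, of which there is at most one, names a mark $z$ and more than $\deg\varphi_i$ further marks, distinct on level $i-1$. It requires the latter to lie in the union of two fibres of $\varphi_i$, neither containing $z$. All later steps must have $y_\infty=z$.
\end{itemize}
A power step of degree $q$ and a test step can be expressed by the respective identities
\begin{equation}
\label{fibres}
\begin{aligned}
\varphi_i^*\big(\varphi_i(c)-\varphi_i(y_\infty)\big)&=q\,c-q\,y_\infty,\\
\varphi_i^*\big(\varphi_i(y_0)-\varphi_i(y_\infty)\big)&=a\,y_0+b\,y_1-n\,y_\infty
\end{aligned}
\end{equation}
of divisors. For a test step one needs in addition
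\begin{equation}
\label{sign}
\dv(\mathrm{sgn}_i)\equiv\varphi_i(y)-\varphi_i(y_\epsilon)\pmod 2.
\end{equation}
Here $\mathrm{sgn}_i$ is the sign of the monodromy action of $\varphi_i$, and $\epsilon=0$ for odd $n$, $\epsilon=\infty$ for even $n$. Indeed, the inertia generators of $B_{a,b}$ are odd exactly over $\epsilon$ and $B_{a,b}(a/n)$.

\subsection{Enforcing a diagram by a monodromy group}
\label{group}
Fix a diagram $\D$. Put $\Delta=\prod\deg\varphi_i$ and $R=\binom k2$. Choose distinct primes $p$ and $p_{ij}$ ($1\le i<j\le k$), all larger than $2\Delta+2R+1$, and put $N_{ij}=2p\,p_{ij}$. Choose a prime $\ell>\prod N_{ij}$ with $\ell\equiv-1 \pmod{\prod p_{ij}}$. In particular $\ell>\Delta$ and $\ell>6R$.

An \emph{envelope} of a chain satisfying $\D$ is a function $F=\varphi_l\circ\dots\circ\varphi_1\circ\mu\circ\tau$ such that, in suitable coordinates:
\begin{itemize}
\item $\tau$ is a composite of $R$ functions $\tau_{ij}$ equivalent to $x^{N_{ij}}$, and $\infty$ is not a branch point of $\tau$;
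\item $\mu$ is a polynomial of degree $\ell$, divisible by $x^{\ell-2R}$;
\item the two branch points of $\tau_{ij}$ are carried to $x_i$ and $x_j$ on level $0$.
\end{itemize}
Let $\Li(\D)$ be the finite set of monodromy groups of envelopes of chains over $\cc$ satisfying $\D$. This set is computable from $\D$. Indeed, all marks lie above branch points of $F$, and all our conditions concern only images and ramification indices of points above branch points. So it suffices to run through the genus zero tuples of degree $\deg F$, together with their chains of block systems.

\begin{lemma}
\label{envelope}
A chain over $K$ satisfying $\D$ has infinitely many inequivalent envelopes over $K$.
\end{lemma}
\begin{proof}
Build $\tau$ over $\qq$ one factor at a time. After each power map, apply a fractional linear map which moves all branch points obtained so far to positive rational numbers. The next power map is injective on these, so $\tau$ has $2R$ distinct positive rational branch points. Choose a coordinate on level $0$ in which the marks are finite. By interpolation there is a monic $\mu_0\in K[x]$ of degree $2R$ such that $\mu=x^{\ell-2R}\mu_0$ takes the required values.

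The branch points of the first factor applied and the ramification points of the second have a cross-ratio for which infinitely many values can be chosen. Since a function has only finitely many intermediate fields, this gives infinitely many equivalence classes.
\end{proof}

\begin{prop}
\label{recog}
If some $F'\in\qq(x)$ has its monodromy group in $\Li(\D)$, then some chain over $\qq$ satisfies $\D$.
\end{prop}
\begin{proof}
Let $F$ be an envelope over $\cc$ with the same pair $(G,H)$ as $F'$. The subgroups which describe the decomposition of $F$ give a decomposition of $F'$ over $\cc$, with factors $\varphi_i'$, $\mu'$, $\tau'_{ij}$ of the same degrees. The $\tau_{ij}'$ are again cyclic Galois covers. Let $L_i$ and $L_i'$ denote the function fields of level $i$.

\emph{Step 1: the marks of $F'$.} The transfer of a suitable faithful character of $\tau_{ij}$ is a homomorphism $\chi_{ij}:G_{L_0}\to\zz/N_{ij}$ with divisor $x_i-x_j$ for $F$. A cyclic cover $\pp^1\to\pp^1$ is totally ramified at two points and unramified elsewhere. So for $F'$ the divisor of $\chi_{ij}$ is a unit times a difference of two points. These points are distinct, since $\chi_{ij}\neq0$. Call this pair of points the edge $e_{ij}$.

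Modulo $p$, the $\chi_{1j}$ are linearly independent, and $\chi_{ij}=\chi_{1j}-\chi_{1i}$ for $1<i<j$. Hence $e_{1i}$ and $e_{1j}$ meet in exactly one point, at which the coefficients of the two divisors agree. By independence, no three of the $e_{1j}$ form a triangle. So they all share a point $x_1'$, and $e_{1j}=\{x_1',x_j'\}$ with distinct points $x_j'$. It follows that for $F'$
$$\dv\chi_{ij}\equiv \lambda\,(x_i'-x_j')\pmod p,\qquad \dv\chi_{ij}\equiv x_i'-x_j'\pmod 2,$$
with $\lambda\not\equiv0$ independent of $i,j$. We take the $x_j'$ as marks.

\emph{Step 2: the $\varphi_i'$ satisfy $\D$.} Two marks $x_i,x_j$ agree on a level if and only if the transfer of $\chi_{ij}$ to that level vanishes modulo $p$. The same holds for $x'_i,x'_j$, so the coincidences are the same in both chains. By $(*)$, the relations \eqref{sign} hold for the $\varphi_i'$, and the relations \eqref{fibres} hold modulo $p$. All coefficients in \eqref{fibres} have absolute value at most $\Delta<p/2$, so these relations hold exactly.

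\emph{Step 3: level $0$ is defined over $\qq$.} Let $O$ be the subgroup generated by all $\ell$-elements of $G$. By Section \ref{background} it suffices to show $HO=G_{L_0}$, and we may check this for $F$.

Since $\ell>\Delta$, the fixed field $L$ of $HO$ contains $L_0$. The degree $[L:L_0]$ is prime to $\ell$, so it divides $\deg\tau<\ell$. In particular $L$ is linearly disjoint over $L_0$ from the source field $L_\mu$ of $\mu$. The extension $LL_\mu/L_\mu$ is unramified outside the at most $2R$ branch points of $\tau$.

Every point $y\ne0$ on level $0$ has a preimage under $\mu$ which has ramification index $1$ or $\ell$ and is not a branch point of $\tau$. For $y=\infty$, take $\infty$. For finite $y$, the fibre has at least $\ell-4R>2R$ simple points, because the derivative of $\mu$ has at most $2R$ non-zero roots, counted with multiplicity. By linear disjointness, every ramification index of $L/L_0$ over $y$ therefore divides $\ell$, and so equals $1$. Thus $L/L_0$ has at most one branch point, and $L=L_0$.

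\emph{Step 4: the marks are rational.} The ramification indices of $\mu$ are at most $2R+1$, or lie between $\ell-2R$ and $\ell$. None is divisible by $p_{ij}$. So the Galois closure of $\mu\circ\tau$ has inertia of order divisible by $p_{ij}$ only over $x_i$ and $x_j$. It therefore contains exactly one cyclic extension of $L_0$ of degree $p_{ij}$, the one given by $\chi_{ij}$ modulo $p_{ij}$. This uniqueness is a property of $(G,H)$. Hence the corresponding extension of $L'_0$ is stable under $\mathrm{Aut}(\cc)$, and so is its branch locus $\{x_i',x_j'\}$. As $k\geq3$, every $x'_j$ is rational.

\emph{Step 5: all levels are defined over $\qq$.} Assume this for level $i-1$. For a power or test step, \eqref{fibres} shows that $L_i'$ is generated by a function whose divisor is supported on rational points. This function can be scaled to be defined over $\qq$.

For the free step, normalize $f=\varphi_i'$ so that the two named fibres go to $0$ and $1$, and $z$ goes to $\infty$. The function $\Psi=\varphi_l'\circ\dots\circ\varphi'_i$ is defined over $\qq$, because $F'$ is. All later maps are totally ramified at $z$, so the rational divisor $\Psi^*(\Psi(z))$ is a multiple of the pole divisor of $f$. Hence $f$ and $f^\sigma$ have the same pole divisor for all $\sigma\in\mathrm{Aut}(\cc)$. Then $f-f^\sigma$ has at most $\deg f$ poles and vanishes at more than $\deg f$ marks. So $f=f^\sigma$.
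\end{proof}

\subsection{Forcing the positions of marks}
\label{pins}
In this subsection, diagrams have only power and test steps, all with the same mark $y_\infty$. We put this mark at $\infty$ on every level, so that all maps are polynomials. Three distinct rational numbers are affinely equivalent to $0,1,r/s$, with $r,s$ coprime and $s>0$. Their \emph{height} $\max(|r|,s,|s-r|)$ does not depend on their order. The triple $0,1,a/n$ has height $n$.

\begin{lemma}
\label{unique}
Let $n=a+b\ge9$, and let $y\in\qq\setminus\{0,1\}$ be such that $0,1,y$ has height at most $n$. Then $y$ is the only rational point in its fibre under $B_{a,b}$.
\end{lemma}
\begin{proof}
By symmetry assume $a\ge n/2$, so that $2^a>2n$. Write $y=r/s$ as above. Then $B_{a,b}(y)$ has denominator $s^n$. So any rational point in the fibre has the form $r'/s$, with $r^a(s-r)^b=r'^a(s-r')^b$. As $a,b$ are coprime, there is a positive $w\in\qq$ with
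$$|r'/r|=w^b,\qquad |s-r|/|s-r'|=w^a.$$
Since $|s-r|<2^a$, the numerator of $w$ is $1$. Hence $|r'|\le|r|$ and $|s-r'|\le2n<2^a$, so $w=1$. Now $|r'|=|r|$ and $|s-r'|=|s-r|$ give $r'=r$.
\end{proof}

The next lemma fixes the marks at the \emph{start} of a chain in any desired position.

\begin{lemma}
\label{accept}
Given distinct $t_1,\dots,t_m\in\qq$ with $m\geq2$, one can compute a diagram with the following property. Distinct rational points $\infty,t_1',\dots,t_m'$ are the marks on level $0$ of a chain over $\qq$ satisfying it if and only if $(t_j')$ is an affine image of $(t_j)$.
\end{lemma}
\begin{proof}
For $m=2$ no steps are needed. For $m\ge3$, begin with a power step of degree $5$ centred at the smallest $t_j$. Among the images of the $t_j$, choose a triple of maximal height $n$. Triples containing the centre show that $n\ge32$. Normalize the chosen triple to $0<a/n<1$, and append the corresponding test step. By Lemma \ref{unique} it identifies $0$ with $1$ and no other two marks. Require the remaining $m-1$ points to be distinct, and append the diagram which induction provides for them.

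Conversely, consider a chain over $\qq$ satisfying this diagram, in coordinates where this test step is $B_{a,b}$. By induction, the $m-1$ points after the test step are an affine image of the original ones. Two of them are $0$ and $B_{a,b}(a/n)$, so they equal the original ones. Lemma \ref{unique} determines the marks before the test step. Injectivity of $x^5$ on $\qq$ then determines those on level $0$, up to an affine map.
\end{proof}

We also need to fix many marks at the \emph{end} of a chain. Here the argument is arithmetic, and we have no control over the resulting positions.

\begin{prop}
\label{pin}
For every $m\geq2$ there are a diagram $\D_m$, $m$ of its marks, and distinct $s_1,\dots,s_m\in\qq$ with the following properties. Some chain over $\qq$ satisfies $\D_m$. In every such chain, these marks lie at $s_1,\dots,s_m$ on the last level, up to an affine map.

These data can be computed if one can list the rational points of given curves
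\begin{equation}
\label{fermat}
nu^5-av^5=b\qquad(a,b\geq1,\ n=a+b).
\end{equation}
\end{prop}
\begin{proof}
We extend step by step a diagram, a \emph{model} chain over $\qq$ satisfying it, and a set of \emph{active} marks, which the diagram requires to be finite and distinct on the last level. We also keep a finite set $\Sigma$ of affine classes of tuples of distinct rational numbers. It contains the positions of the active marks on the last level of every chain over $\qq$ satisfying the diagram. At the start there are no steps, two active marks, and $|\Sigma|=1$.

\emph{Adding an active mark.} The model is a non-constant polynomial map, so it is unbounded on $\qq$. We can therefore choose two new marks on level $0$, and an affine coordinate on the last level, such that there the active marks $z_i$ and the new marks $u,v$ satisfy
$$0=z_1<\dots<z_h=1<u<v,\qquad \frac an:=\frac{u^5-1}{v^5-1}<\frac18,$$
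with $a/n$ in lowest terms. Then $n\ge9$. Append the power step $x^5$, followed by the test step of type $(a,n-a)$ with $(y_0,y_1,y)=(z_h,v,u)$. Declare $u$ active.

In the model the active marks stay distinct. Indeed, $z_h$ goes to $0$, the marks $z_1,\dots,z_{h-1}$ lie on the negative axis, where $B_{a,b}$ is injective and non-zero, and Lemma \ref{unique} applies to $u$.

Now take any chain over $\qq$ satisfying the new diagram, with $z_1=0$ and $z_h=1$ on the former last level. By Lemma \ref{unique}, the positions of $u,v$ on that level satisfy \eqref{fermat}. This curve has genus $6$, so it has finitely many rational points \cite{Fa}. These points and the old $\Sigma$ give a new finite set $\Sigma$. We repeat this until there are $4m$ active marks.

\emph{Separating the elements of $\Sigma$.} We next make $\rho=(z_3-z_1)/(z_2-z_1)$ injective on $\Sigma$. If two elements have the same $\rho$, they differ in the affine class of $(z_1,z_2,z_3,z_j)$ for some $j>3$. Append a power step of odd degree $q$ centred at $z_j$, and replace $\Sigma$ by its image. If $(z_j,z_1,z_2,z_3)=(0,1,\beta,\gamma)$, the new value of $\rho$ is $(\gamma^q-1)/(\beta^q-1)$.

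Suppose that $(\beta,\gamma)$ and $(\beta',\gamma')$ give the same value for infinitely many odd $q$. Then for these $q$
$$(\gamma\beta')^q+\gamma'^q+\beta^q=(\gamma'\beta)^q+\gamma^q+\beta'^q.$$
Comparing dominant terms shows that the two triples of bases agree, as multisets, after pairs $\{w,-w\}$ are removed. The triples have the same product, so they agree outright. As $\gamma'\ne1$ and $\beta\ne\gamma$, we get $\beta=\beta'$. As $\beta\neq1$, we then get $\gamma=\gamma'$.

So for large $q$, the new $\rho$ separates any two elements of $\Sigma$ that differed in $(z_1,z_2,z_3,z_j)$. The number of values of $\rho$ increases and $|\Sigma|$ does not. After finitely many repetitions, $\rho$ is injective.

\emph{Selecting the model.} Append a power step of degree $5$, centred at whichever of $z_1,z_2,z_3$ is smallest in the model. Then $\rho$ is still injective on $\Sigma$, and this triple has height at least $32$ in the model. Append the test step for this triple. By Lemma \ref{unique}, every chain over $\qq$ satisfying the diagram has the same $\rho$ as the model before this step. So all its active marks have the same positions as in the model. Finally, $B_{a,b}$ has at most four intervals of monotonicity on $\rr$, so at least $m$ active marks remain distinct.
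\end{proof}

\subsection{The free step}
\label{free}
The equations which we encode directly are systems
\begin{equation}
\label{laurent}
\sum_{i=1}^g\big(A^+_{ji}Y_i+A^-_{ji}Y_i^{-1}\big)=0\quad(0\le j<e),\qquad Y_1=1,
\end{equation}
with coefficients $A^\pm_{ji}\in\qq$ and non-zero unknowns $Y_i$.

\begin{lemma}
\label{encode}
From $P\in\zz[X_1,\dots,X_\nu]$ of degree at most $\delta$ one can compute a system \eqref{laurent} which is solvable in a field $K\subseteq\cc$ if and only if $P$ has a zero in $K^\nu$. The numbers $e,g$ depend only on $\nu,\delta$.
\end{lemma}
\begin{proof}
Introduce an unknown for each monomial of degree at most $\delta$, and express products by squares. This leaves linear equations and equations $y=x^2$. With $q(w)=w^2+w$ and a new unknown $z$, the latter read $2y=q(z+x)+q(z-x)-2q(z)$. Here $z$ is arbitrary, so we may require the three arguments to differ from $0$ and $-1$. For such an argument $w$, the equation $Y=q(w)$ is expressed by $U=w$, $V=w+1$ and $U^{-1}-V^{-1}=Y^{-1}$, with non-zero unknowns $U,V,Y$. Finally, write every other unknown as a difference of two non-zero ones, and constants as multiples of $Y_1$.
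\end{proof}

The following lemma will compensate for our lack of control in Proposition \ref{pin}.

\begin{lemma}
\label{squares}
Let $N=3e(e+1)$, let $s_1<\dots<s_N$ be rational, and let $a_1,\dots,a_N\in\qq^\times$ alternate in sign. For all $b_0,\dots,b_{e-1}\in\qq$ there are $u_i\in\qq^\times$ with $\sum_ia_iu_i^2s_i^j=b_j$ for $0\le j<e$.
\end{lemma}
\begin{proof}
We use two known results on systems of $e$ quadratic forms. Over $\qq_p$, such a system in more than $2e(e+1)$ variables has a nontrivial zero \cite{Le}. Over $\qq$, suppose that the locus where the Jacobian matrix has rank less than $e$ has codimension more than $2e(e+1)$ in affine space, and that there is a nonsingular zero over every $\qq_p$. Then every open cone containing a nonsingular real zero contains a non-zero rational zero \cite[Theorem 1]{Bi}.

Consider the forms $\sum_ia_is_i^ju_i^2-b_ju_0^2$. By Vandermonde's determinant, the Jacobian has rank $e$ wherever at least $e$ of $u_1,\dots,u_N$ are non-zero. So the codimension in question is at least $N+1-e>2e(e+1)$.

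For the same reason, a nontrivial zero with $u_0=0$ has more than $e$ non-zero coordinates, and is nonsingular. Such zeros exist over each $\qq_p$. One also exists over $\rr$, supported on $u_1,\dots,u_{e+1}$, since the linear relation between the vectors $(s_i^j)_{j<e}$, $i\le e+1$, has alternating signs. By the implicit function theorem, this real zero can be moved to a nonsingular one with all coordinates non-zero. So there is a rational zero with all coordinates non-zero, and we scale it to $u_0=1$.
\end{proof}

Now fix a system \eqref{laurent}, and put
$$r=6ge(e+1),\qquad D=r-e-1,\qquad d=9r+D,\qquad m=19r+D.$$
Take the $m$ numbers provided by Proposition \ref{pin}. Let $I$ consist of the $r$ largest, and $S$ of the other $18r+D$. Split $I$ into $2g$ sets $I_i^+,I_i^-$ ($1\le i\le g$), each of $3e(e+1)$ consecutive elements. Put
$$W=\prod_{s\in S}(x-s),\qquad w_s=\prod_{s'\in I\setminus\{s\}}(s-s')^{-1}\quad(s\in I).$$
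By Lagrange interpolation, numbers $h_s$ ($s\in I$) are the values of a polynomial of degree at most $D$ if and only if
\begin{equation}
\label{checks}
\sum_{s\in I}w_ss^jh_s=0\qquad(0\le j<e).
\end{equation}
The $w_s$ alternate in sign, and $W>0$ on $I$. By Lemma \ref{squares}, a search will find $u_s\in\qq^\times$ such that the numbers $\alpha_s=\pm W(s)u_s^2$ ($s\in I_i^\pm$) satisfy
\begin{equation}
\label{moments}
\sum_{s\in I_i^\pm}w_ss^j\alpha_s=A^\pm_{ji}\qquad\text{for all }i,j.
\end{equation}

Factor $W=W_0W_1\cdots W_{10}$ into monic polynomials, with $\deg W_0=D$, $\deg W_1=\deg W_2=5r$, and the others of degree $r$. For polynomials $V_1,\dots,V_4\in\qq[x]$ of degree less than $r$, put
$$M=\begin{pmatrix}W_1&0\\0&W_2\end{pmatrix}
\begin{pmatrix}W_3&V_1\\0&W_4\end{pmatrix}
\begin{pmatrix}W_5&0\\V_2&W_6\end{pmatrix}
\begin{pmatrix}W_7&V_3\\0&W_8\end{pmatrix}
\begin{pmatrix}W_9&0\\V_4&W_{10}\end{pmatrix}
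\begin{pmatrix}1&0\\0&W_0\end{pmatrix}.$$
Then $\det M=W$, and at $x=\infty$
\begin{equation}
\label{degree}
M=x^{9r}\big(1+O(1/x)\big)\diag(1,W_0).
\end{equation}
The values of the $V_j$ on $I$ are arbitrary, and every element of $SL_2(\qq)$ is a product of four alternately upper and lower unipotent matrices. So for each $s\in I$ we can prescribe $M(s)$ to be any rational matrix of determinant $W(s)$. We choose
$$M(s)=\begin{pmatrix}u_s^{-1}&0\\0&W(s)u_s\end{pmatrix}\quad(s\in I_i^+),\qquad
M(s)=\begin{pmatrix}0&-W(s)u_s\\u_s^{-1}&0\end{pmatrix}\quad(s\in I_i^-).$$
On $\pp^1$ these act as $h\mapsto h/\alpha_s$ and $h\mapsto\alpha_s/h$, respectively.

For $s\in S$, the matrix $M(s)$ has rank one, since $s$ is a simple root of $\det M$. Its image is a point $t_s\in\pp^1(\qq)$. We have $t_s=0$ at the roots of $W_1$, and $t_s=\infty$ at those of $W_2$. We also put $t_s=1$ for $s\in I_1^+$.

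\begin{prop}
\label{interp}
The system \eqref{laurent} is solvable in $K$ if and only if there are a subset $S'\subseteq S$ and a function $f\in K(x)$ of degree $d-|S'|\geq1$ such that
\begin{itemize}
\item[(i)] $f(s)=t_s$ for all $s\in(S\setminus S')\cup I_1^+$;
\item[(ii)] $f$ is constant on each set $I_i^+\cup I_i^-$.
\end{itemize}
\end{prop}
\begin{proof}
Let $(Y_i)$ be a solution. By \eqref{checks} and \eqref{moments}, there is $h\in K[x]$ of degree at most $D$ with $h(s)=\alpha_sY_i^{\pm1}$ for $s\in I_i^\pm$. Put $(f_1,f_2)^T=M\,(h,1)^T$ and $f=f_1/f_2$. By \eqref{degree}, $\max(\deg f_1,\deg f_2)=d$. Multiplication by the adjugate of $M$ shows that $\gcd(f_1,f_2)$ divides $W$. Let $S'$ be its set of roots. Then $\deg f=d-|S'|$, and $f(s)=t_s$ on $S\setminus S'$. On $I_i^+\cup I_i^-$ we have $f=Y_i$. As $|S'|\le d<10r$, some root of $W_1W_2$ lies outside $S'$. So $f$ takes the value $0$ or $\infty$ as well as $1$, and is non-constant.

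Conversely, let $S'$ and $f$ be given. Multiply the numerator and denominator of $f$ by $\prod_{s\in S'}(x-s)$, obtaining $f_1,f_2$ of degree at most $d$. For every $s\in S$, the vector $(f_1(s),f_2(s))^T$ lies in the image of $M(s)$, so it is killed by the adjugate. Hence $(h_1,h_2)^T=M^{-1}(f_1,f_2)^T$ has polynomial entries. By \eqref{degree}, $h_1$ and $W_0h_2$ have degree at most $D$, so $h_2$ is constant. It is non-zero, since otherwise $f=\infty$ on $I_1^+$. Thus $h=h_1/h_2$ is a polynomial of degree at most $D$.

Let $Y_i$ be the value of $f$ on $I_i^+\cup I_i^-$. From $Y_i=h(s)/\alpha_s$ on $I_i^+$ we get $Y_i\ne\infty$, and from $Y_i=\alpha_s/h(s)$ on $I_i^-$ we get $Y_i\neq0$. Now \eqref{checks} and \eqref{moments} give \eqref{laurent}.
\end{proof}

\begin{satz}
\label{main}
For all $\nu,\delta$ there is an algorithm which attaches to each $P\in\zz[X_1,\dots,X_\nu]$ of degree at most $\delta$ a finite set $\Li(P)$ of transitive permutation groups, with the following properties.
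\begin{itemize}
\item[(a)] If some group in $\Li(P)$ is the monodromy group of a rational function over $\qq$, then $P$ has a zero in $\qq^\nu$.
\item[(b)] If $P$ has a zero over a field $K\subseteq\cc$, then some group in $\Li(P)$ is the monodromy group of infinitely many inequivalent rational functions over $K$.
\end{itemize}
\end{satz}
\begin{proof}
Pass to a system \eqref{laurent} by Lemma \ref{encode}. The number $m$ depends only on $\nu$ and $\delta$, so the finite data of Proposition \ref{pin} can be built into the algorithm. Compute $M$ and the $t_s$.

For each $S'\subseteq S$ with $|S'|<d$, form a diagram $\D(S')$ as follows. Start with $\D_m$, and append a free step of degree $d-|S'|$. After this step, require the marks in each set $I_i^+\cup I_i^-$ to agree, and require two marks in $(S\setminus S')\cup I_1^+$ to agree exactly when their $t_s$ do. Take $z\in I_1^+$. The further marks named in the free step are the roots of $W_1W_2$ outside $S'$, of which there are at least $10r-|S'|>d-|S'|$. If these all have the same $t_s$, no map of this degree exists and we discard $S'$. Otherwise the $t_s$ include $0,1,\infty$. Append the diagram of Lemma \ref{accept} for the distinct values $t_s$, in a coordinate which moves $t_z=1$ to $\infty$, with $y_\infty=z$.

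Let $\Li(P)$ be the union of the sets $\Li(\D(S'))$.

In case (a), Proposition \ref{recog} gives a chain over $\qq$ satisfying some $\D(S')$. By Proposition \ref{pin} and Lemma \ref{accept}, its free step is, in suitable coordinates over $\qq$, a function $f$ as in Proposition \ref{interp}. So $P$ has a rational zero.

In case (b), Proposition \ref{interp} gives $S'$ and $f\in K(x)$. Placing $f$ between the chains of Proposition \ref{pin} and Lemma \ref{accept} gives a chain over $K$ satisfying $\D(S')$. Now apply Lemma \ref{envelope} and the finiteness of $\Li(P)$.
\end{proof}

\section{Undecidability and the local-global principle}
The algorithm of Theorem \ref{main} depends on $\nu$ and $\delta$ in a non-effective way, through Faltings' theorem. This can be removed by applying the theorem to the curves \eqref{fermat} themselves.

\begin{satz}
\label{equiv}
The following problems are Turing equivalent:
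\begin{itemize}
\item[(M)] to decide whether a given finite permutation group is the monodromy group of a rational function over $\qq$;
\item[(H)] to decide whether a given polynomial over $\zz$, in any number of variables, has a rational zero.
\end{itemize}
\end{satz}
\begin{proof}
Assume an oracle for (M). By Theorem \ref{main} we can decide (H) for polynomials of degree at most $10$ in $10$ variables. This suffices to list the rational points of a curve \eqref{fermat}, as follows. A point is determined by its coordinate $u$. For each open interval complementary to the values of $u$ already found, ask whether there is a point with $u$ in that interval. An inequality $y>0$ is expressed over $\qq$ by $y(X_1^2+\dots+X_4^2)=1$, and equations are combined by summing their squares, so the question is within the stated bounds. If the answer is yes, find a new point by search. This process ends, by Faltings' theorem. So with the oracle, the data of Proposition \ref{pin} are computable for all $m$. Then $\Li(P)$ is computable for all $P$, and we can decide (H).

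Conversely, the functions of degree $N$ with given cycle types over their branch points form a constructible set of coefficient vectors. The monodromy group is locally constant on this set, since the branch points do not collide. Split these finitely many sets into irreducible locally closed pieces, and compute the group at one algebraic point of each piece. This gives equations and inequations over $\qq$ for the set of functions with a given group. So (M) reduces to (H).
\end{proof}

The main theorem of \cite{OAI} states that no algorithm solves (H).

\begin{kor}
\label{undec}
Granting that theorem, no algorithm solves (M). Nor does any algorithm decide, for a genus zero tuple of conjugacy classes of a transitive permutation group, whether it belongs to some rational function over $\qq$, or whether it belongs to infinitely many inequivalent ones.
\end{kor}
\begin{proof}
The first claim follows from Theorem \ref{equiv}. A group has finitely many genus zero class tuples, and they can be listed. By Theorem \ref{main}(a) and (b), an algorithm for either of the other questions could therefore replace the oracle in the first half of the previous proof.
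\end{proof}

\begin{kor}
There is a finite permutation group which is the geometric monodromy group of a rational function over $\rr$ and over every $\qq_p$, but not over $\qq$.
\end{kor}
\begin{proof}
Selmer's curve $P=3X_1^3+4X_2^3+5=0$ has points over all completions of $\qq$, and none over $\qq$. Let $K$ be its function field, embedded in $\cc$. By Theorem \ref{main}, some group in $\Li(P)$ occurs over $K$ and not over $\qq$. The curve is smooth, so over each completion it has a point with a transcendental coordinate. Hence $K$ embeds in every completion, and the geometric monodromy group does not depend on the embedding.
\end{proof}

\section{Suggestions for further research}
The groups constructed here are very large and far from primitive. The results therefore leave room for the classification of primitive families proposed in \cite{Koe}, and they do not decide whether $M_{23}$ occurs for a rational function over $\qq$. Granting \cite{OAI}, they do show that an effective classification cannot extend to all transitive groups.

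Two variants are not settled by our method. One is to prescribe only the arithmetic monodromy group, that is, the Galois group of $F(X)-t$ over $\qq(t)$. The other is to restrict to polynomials $F\in\qq[x]$. Both the envelopes and the free step use non-polynomial maps in an essential way.

\begin{thebibliography}{99}
\bibitem{Be} G.~V.~Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 267--276.
\bibitem{Bi} B.~J.~Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.
\bibitem{De} P.~D\`ebes, \emph{Hurwitz spaces and inverse Galois theory}, arXiv:2601.06532.
\bibitem{DDH} S.~Diaz, R.~Donagi, D.~Harbater, \emph{Every curve is a Hurwitz space}, Duke Math. J. 59 (1989), 737--746.
\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.
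\bibitem{FM} D.~Frohardt, K.~Magaard, \emph{Composition factors of monodromy groups}, Ann. of Math. 154 (2001), 327--345.
\bibitem{GT} R.~Guralnick, J.~Thompson, \emph{Finite groups of genus zero}, J. Algebra 131 (1990), 303--341.
\bibitem{M23} X.~Huang, B.~Jackson, K.-H.~Lee, B.~Poonen, R.~Pries, S.~Zhang, \emph{The Mathieu group $M_{23}$ is a Galois group over $\qq$}, arXiv:2608.08538.
\bibitem{Koe} J.~K\"onig, \emph{On rational functions with monodromy group $M_{11}$}, arXiv:1503.06686.
\bibitem{Le} D.~Leep, \emph{Systems of quadratic forms}, J. Reine Angew. Math. 350 (1984), 109--116.
\bibitem{MSV} K.~Magaard, S.~Shpectorov, H.~V\"olklein, \emph{A GAP package for braid orbit computation and applications}, Experiment. Math. 12 (2003), 385--393.
\bibitem{Mn} N.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.
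\bibitem{Mue} P.~M\"uller, \emph{Primitive monodromy groups of polynomials}, Contemp. Math. 186 (1995), 385--401.
\bibitem{NZ} D.~Neftin, M.~Zieve, \emph{Monodromy groups of indecomposable coverings of bounded genus}, arXiv:2403.17167.
\bibitem{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{Voe} H.~V\"olklein, \emph{Groups as Galois groups}, Cambridge University Press, 1996.
\end{thebibliography}
\end{document}
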